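\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Del}{\operatorname{Del}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{theor}{Theorem}
\newtheorem*{propo}{Proposition}

\title{Cohomology of varieties over close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
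Let $K$ and $K'$ be complete discretely valued fields with perfect residue field of characteristic $p$, whose rings of integers agree modulo the $N$-th power of the maximal ideal. Deligne identified the quotients of their Galois groups by a ramification subgroup. We prove that this identification matches the $\ell$-adic cohomology ($\ell\neq p$) of smooth proper varieties whose models agree modulo the same power, as soon as $N>2h$, where $h$ is the loss of precision in Hensel's lemma on the models. This bound is optimal, and involves neither the dimension, nor the degree, nor $\ell$. We also show that the ramification breaks of the cohomology are at most $\max(0,2h-1)$. The proof compares tubular neighbourhoods over the two fields by tilting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field with uniformizer $\pi$ and perfect residue field $k$ of characteristic $p>0$. A second such field $K'$ is \emph{$N$-close} to $K$ if we are given a ring isomorphism $\OO_K/\pi^N\simeq\OO_{K'}/\pi'^N$. The two fields need not have the same characteristic: $\Q_p(p^{1/N})$ is $N$-close to $\mathbb{F}_p((t))$. Building on an idea of Krasner, Deligne \cite{Del84} constructed in this situation an isomorphism
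\[ \Del : G_K/G_K^N \xrightarrow{\ \sim\ } G_{K'}/G_{K'}^N, \]
where $G_K^u$ is the upper ramification filtration of the absolute Galois group.

Deligne's theorem concerns varieties of dimension zero. In this paper we settle the corresponding question in all dimensions: if two smooth varieties over $K$ and $K'$ have congruent models, does $\Del$ match their cohomology, and how deep must the congruence be?

The answer depends on a single number. Let $\fX$ be a proper $\OO_K$-scheme, or more generally a separated formal $\OO_K$-scheme of finite type, with smooth generic fibre $X$. We call $\fX$ \emph{$h$-smooth} if Hensel's lemma holds on it in the usual form: a solution of the equations to precision $j>2h$ agrees to precision $j-h$ with an exact solution (Definition \ref{defh}). Every such $\fX$ is $h$-smooth for some $h$. For a projective hypersurface one can take the valuation of the discriminant. Let $C$ and $C'$ be completed algebraic closures of $K$ and $K'$. We prove:

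\begin{theor}\textbf{\ref{main}}
Let $\Lambda$ be $\Z/m\Z$ with $m$ prime to $p$, or $\Z_\ell$ or $\Q_\ell$ with $\ell\neq p$. Let $\fX$ be $h$-smooth over $\OO_K$.
\begin{enumerate}
\item The group $G_K^u$ acts trivially on $H^*(X_C,\Lambda)$ for $u>\max(0,2h-1)$.
\item Let $K'$ be $N$-close to $K$, with $N\geq2$ and $N>2h$, and let $\fX'$ be $h$-smooth over $\OO_{K'}$. Every isomorphism $\fX/\pi^N\simeq\fX'/\pi'^N$ over $\OO_K/\pi^N$ induces an isomorphism of graded algebras
\[ H^*(X_C,\Lambda)\simeq H^*(X'_{C'},\Lambda) \]
which is equivariant for $\Del$.
\item These isomorphisms commute with pairs of morphisms over $\OO_K$ and $\OO_{K'}$ which agree modulo $\pi^N$.
\end{enumerate}
\end{theor}

In particular $X$ and $X'$ have, in each degree, the same conductor, the same monodromy filtration and, if $k$ is finite, the same local $L$-factor. Assertion (2) is false for $N=2h$, whatever $p$ is (Remark \ref{sharp}). Under a Jacobian form of the hypothesis, it is enough to check it on $\fX$ and to assume $\fX'$ flat (Lemma \ref{inherit}).

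Several related results were known. Close fields have been used for Hecke algebras by Kazhdan \cite{Kaz}, for tori by Chai and Yu \cite{CY}, and for the local Langlands correspondence by Li-Huerta \cite{LH}. When $K=K'$, invariance under sufficiently small perturbations goes back to Berkovich \cite{Ber94}, Huber \cite{Hub98} and Kisin \cite{Kis}, and was made uniform in $\ell$ by K.~Ito \cite{ItoK}; these theorems do not say how small. For semistable schemes, Nakayama \cite{Nak} showed that nearby cycles depend only on the logarithmic special fibre. Finally, if $X$ and $X'$ are fibres of a single family, one can apply Deligne's theorem to a finite cover of the base which trivializes the cohomology modulo $m$. The precision obtained in this way is not explicit and depends on the family. We know of no earlier general bound like the one above, even for $K=K'$.

The theorem is deduced from a statement with no smoothness hypothesis. Given a scheme over $\OO_K/\pi^N$, covered by affine charts, we replace the equations $f=0$ of the charts by the inequalities $v(f)\geq N$. This gives a diagram $T_\bullet$ of semi-algebraic subsets of polydiscs over $K$, which we call tubes, and a diagram $T'_\bullet$ over $K'$.

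\begin{propo}\textbf{\ref{equiv}}
There is an isomorphism $H^*(T_{\bullet,C},\Z/m\Z)\simeq H^*(T'_{\bullet,C'},\Z/m\Z)$ which is equivariant for $\Del$.
\end{propo}

Abbes and Saito \cite{AS} used the connected components of tubes to define ramification groups. Hattori \cite{Hat} compared these components over close fields by tilting, when $p=0$ in $\OO_K/\pi^N$, and we follow his strategy. Tilting a tube in order to study higher cohomology is Scholze's idea \cite{Sch12}; see also Vezzani \cite{Vez}. It realizes the cohomology of $T_\bullet$ only as a direct summand of a larger group, and it respects only a subgroup of $G_K$ of infinite index when $K$ has characteristic $0$. Our work consists in showing that the summand, and the action of the whole of $G_K$ on it, depend only on the data modulo $\pi^N$.

In section \ref{complements} we treat open varieties and give some consequences. We prove nothing for $\ell=p$.

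\subsection*{Notations}
Valued fields are complete for a non-trivial real valuation $v$, normalized on extensions of $K$ by $v(\pi)=1$. The valuation of a vector is the minimum of those of its entries. For a valued field $\KK$ and a real number $j>0$, we write $\OO_\KK/(j)$ for the quotient of $\OO_\KK$ by $\{v\geq j\}$. Until \S\ref{statement}, $\Lambda=\Z/m\Z$ with $m$ prime to $p$.

\subsubsection*{Close fields}
We fix $N\geq2$ and set $A=\OO_K/\pi^N=\OO_{K'}/\pi'^N$, where $\pi'$ is chosen to have the same image as $\pi$. Let $W=W(k)$. Then $\OO_K=W[[u]]/(E)$ with $u\mapsto\pi$, where $E$ is an Eisenstein polynomial or $E=p$. Likewise $\OO_{K'}=W[[u]]/(E')$, and the two maps $W[[u]]\to A$ coincide.

\subsubsection*{Formal schemes and cohomology}
Formal schemes are separated and topologically of finite type. A proper scheme is identified with its completion, which does not change the cohomology of the generic fibre. For quasi-compact separated rigid spaces, the \'etale cohomology groups of Berkovich and Huber with coefficients in $\Lambda$ agree \cite[8.3.5]{Hub96}. The action of $G_K$ on them is continuous \cite[5.3.5]{Ber93}.

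\subsubsection*{Tilting} (see \cite[\S3.5]{KL} and \cite{Sch12})
Let $\Phi$ be a perfect valued field of characteristic $p$. Let $\xi=[\xi_0]+p\eta\in W(\OO_\Phi)$, where $\eta$ is a unit and $v(\xi_0)>0$; we allow $\xi_0=0$. Then $W(\OO_\Phi)/\xi$ is the ring of integers of a perfectoid field $\Phi^\sharp$ with tilt $\Phi$. The image $z^\sharp$ of $[z]$ has valuation $v(z)$. Tilting identifies perfectoid spaces over $\Phi^\sharp$ and over $\Phi$, and preserves topological spaces, rational subsets and \'etale sites \cite[6.3, 7.12]{Sch12}. We will use the following base change theorem.

\begin{propo}\cite[Corollary 16.10]{Sch17}
Let $a:Y\to\Spa\Phi$ be a quasi-compact quasi-separated perfectoid space, and $Z\to\Spa\Phi$ any perfectoid space. Then the $i$-th direct image of $\Lambda$ by $Y\times_\Phi Z\to Z$ is the pull-back of $R^ia_*\Lambda$.
\end{propo}

Let $F$ be the completed perfection of $k((t))$, with $v(t)=1$, and let $\Omega$ be its completed algebraic closure. For $\xi=E([t])$, the field $F^\sharp$ is the completion of $K(\pi^{1/p^\infty})$ and $t^\sharp=\pi$. We take $C=\Omega^\sharp$. Thus $G_K$ acts on $\Omega$, and it contains $G_F$. In the same way we take for $C'$ the untilt of $\Omega$ defined by $E'([t])$.

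\section{$h$-smooth formal schemes}

\begin{defi}\label{defh}
Let $h\geq0$ be a real number. A formal $\OO_K$-scheme $\fX$ is \emph{$h$-smooth} if its generic fibre is smooth and the following holds. For every algebraically closed valued extension $\KK$ of $K$ and every $j>2h$, each point of $\fX(\OO_\KK/(j))$ is congruent modulo $(j-h)$ to a point of $\fX(\OO_\KK)$.
\end{defi}

For $\fX=\Spf\OO_K\langle x_1,\dots,x_n\rangle/(f_1,\dots,f_q)$ the condition reads: if $a\in\OO_\KK^n$ and $v(f(a))>2h$, there is $b$ with $f(b)=0$ and $v(a-b)\geq v(f(a))-h$. It is \'etale local on $\fX$, and remains true if $h$ is increased.

\begin{rem}
The scheme $x_1\cdots x_r=\pi$, with $r\geq 2$, is $(1-1/r)$-smooth. Indeed, at a point where $v(x_1\cdots x_r-\pi)>1$, some partial derivative has valuation at most $1-1/r$. So the main theorem applies to semistable schemes with $N=2$.
\end{rem}

The next lemma is the form of Newton's method used by Elkik \cite{Elk}. Let $h$ be an integer. We say that $\fX$ satisfies $(J_h)$ if it is covered by affine open subsets $\Spf P/I$, with $P=\OO_K\langle x_1,\dots,x_n\rangle$, for which there are $g_1,\dots,g_n\in I$ such that
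\begin{equation}\label{jac}
\sum_{i} g_i\frac{\partial f}{\partial x_i}\equiv\pi^hf \pmod{I^2+\pi^{h+1}I}\qquad\text{for all } f\in I.
\end{equation}
For instance, if $I=(f)$ and $\pi^h\equiv\sum q_i\,\partial f/\partial x_i \pmod f$, one can take $g_i=q_if$.

\begin{lemma}\label{newton}
If $\fX$ satisfies $(J_h)$, it is $h$-smooth. If $X$ is smooth, $\fX$ satisfies $(J_h)$ for all large $h$.
\end{lemma}

\begin{proof}
Let $\theta$ be the composite of $d:I/I^2\to\bigoplus(P/I)\,dx_i$ with the map $dx_i\mapsto g_i$. By \eqref{jac}, $\theta/\pi^h$ is an endomorphism of the quotient of $I/I^2$ by its $\pi$-power torsion, congruent to $1$ modulo $\pi$. It is therefore invertible. So $d[1/\pi]$ is a split injection and $X$ is smooth.

Let $a\in\OO_\KK^n$ and assume that $\mu=\min_{f\in I}v(f(a))$ is finite and larger than $2h$. Set $a_1=a-g(a)/\pi^h$. Then $v(a_1-a)\geq\mu-h$, and Taylor's formula and \eqref{jac} give
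\[ v(f(a_1))\geq\min(2\mu-2h,\ \mu+1)\qquad\text{for all } f\in I.\]
The iteration thus converges to a zero $b$ of $I$ with $v(a-b)\geq\mu-h$.

Conversely, if $X$ is smooth then $d[1/\pi]$ has a left inverse. Multiplying it by a large power of $\pi$ gives the $g_i$.
\end{proof}

\begin{lemma}\label{inherit}
Assume that $\fX$ satisfies $(J_h)$, that $\fX'$ is flat over $\OO_{K'}$, and that $\fX/\pi^N\simeq\fX'/\pi'^N$ with $N>h$. Then $\fX'$ satisfies $(J_h)$.
\end{lemma}

\begin{proof}
Lifting the coordinates, we write the open subset of $\fX'$ which corresponds to $\Spf P/I$ as $\Spf P'/I'$. The ideals $I$ and $I'$ have the same image in $A[x]$, so we can choose $g'_i\in I'$ congruent to $g_i$. For $f\in I'$, the difference of the two sides of \eqref{jac} lies in $I'$ and in $I'^2+\pi'^{h+1}I'+\pi'^NP'$. Flatness gives $I'\cap\pi'^NP'=\pi'^NI'$, which is contained in $\pi'^{h+1}I'$.
\end{proof}

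\section{Tubes in the affinoid case}

In this section $\fU=\Spf\OO_K\langle x_1,\dots,x_n\rangle/(f_1,\dots,f_q)$ is $h$-smooth, with generic fibre $U$. For a rational number $j>0$, its \emph{tube of level $j$} is the rational domain
\[ T=\{x\ \big|\ v(f(x))\geq j\} \]
of the closed unit polydisc. Huber \cite{Hub98} proved that $T$ and $U$ have the same cohomology for large $j$. We need to know that $j>2h$ is enough.

\begin{lemma}\label{normal}
Let $\KK$ be algebraically closed and $b\in U(\KK)$. After invertible $\OO_\KK$-linear changes of the variables and of the equations, we have
\[ f_i(b+\delta)=e_i\delta_i+O(\delta^2)\quad(i\leq r),\qquad f_i(b+\delta)=O(\delta^2)\quad(i>r), \]
with $v(e_i)\leq h$. Here $O(\delta^2)$ denotes a series with integral coefficients and no term of degree less than $2$.
\end{lemma}

\begin{proof}
Putting the Jacobian matrix in diagonal form over the valuation ring $\OO_\KK$ gives these expansions, with $e_i\neq0$. Assume that $v(e_i)>h$ for some $i\le r$. Let $\delta^0$ be $\lambda$ times the $i$-th basis vector, with $v(\lambda)>v(e_i)$. Then $v(f(b+\delta^0))=v(e_i\lambda)>2h$. So there is $\delta$ with $f(b+\delta)=0$ and $v(\delta-\delta^0)>v(\lambda)$. It satisfies $v(\delta)=v(\delta_i)=v(\lambda)$. The equation $f_i(b+\delta)=0$ then gives $v(e_i)+v(\lambda)\geq2v(\lambda)$, a contradiction.
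\end{proof}

\begin{prop}\label{tube}
If $j>2h$, the restriction $H^i(T_C,\Lambda)\to H^i(U_C,\Lambda)$ is bijective for all $i$.
\end{prop}

\begin{proof}
Increasing $h$ slightly, we may assume that it is rational. Consider the affinoid space
\[ Y=\{(a,b)\in T_C\times U_C\ \big|\ v(a-b)\geq j-h\} \]
and its projections $p_1$ to $T_C$ and $p_2$ to $U_C$. We claim that their geometric fibres are closed polydiscs.

Let $b\in U(\KK)$, and use the coordinates of Lemma \ref{normal}. If $v(\delta)\geq j-h$, the terms $O(\delta^2)$ have valuation at least $2j-2h>j$. So the fibre of $p_2$ over $b$ is
\[ \{\delta\ \big|\ v(\delta)\geq j-h \text{ and } v(e_i\delta_i)\geq j \text{ for } i\leq r\}, \]
which is a polydisc.

Let $a\in T(\KK)$. Since $\fU$ is $h$-smooth, the fibre of $p_1$ over $a$ contains a point $b$. This fibre is then the intersection of $U_\KK$ with the ball $v(x-b)\geq j-h$. Use Lemma \ref{normal} at $b$, and set $\delta=\rho\eta$ with $v(\rho)=j-h$. For $i\leq r$, the series $f_i(b+\rho\eta)/(e_i\rho)-\eta_i$ has coefficients of valuation at least $j-2h>0$. Hence the functions $f_i/(e_i\rho)$ for $i\leq r$, together with $\eta_{r+1},\dots,\eta_n$, are coordinates on the ball. So $f_1=\dots=f_r=0$ defines a polydisc of dimension $n-r$. Our fibre is a closed analytic subspace of it, and has dimension $n-r$ at $b$ because $U$ is smooth. The two are therefore equal, which proves the claim.

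Closed polydiscs are acyclic for $\Lambda$ \cite[\S5]{Ber94}. The maps $p_1$ and $p_2$ are compact, so the stalks of their direct images are the cohomology groups of the geometric fibres \cite[5.3.1]{Ber93}. Thus $p_1^*$ and $p_2^*$ are isomorphisms. The diagonal $U_C\to Y$ is a section of $p_2$, so it induces an isomorphism too. Its composite with $p_1$ is the inclusion of $U_C$ in $T_C$.
\end{proof}

\section{Global tubes and their tilts}\label{global}

In this section and the next we fix a rational number $j$ with $1<j\leq N$, and a separated $A$-scheme of finite type $\overline X$.

\subsection{Frames}
A \emph{frame} of $\overline X$ is a finite affine open covering $(\overline U_\alpha)_{\alpha\in I}$ together with closed immersions $\overline U_\alpha\subset\mathbb{A}_A^{n_\alpha}$. For a non-empty subset $S\subset I$, the intersection $\overline U_S$ of the corresponding charts is closed in $\prod_{\alpha\in S}\mathbb{A}_A^{n_\alpha}$. Lift its equations to $\OO_K$, and let $T_S$ be the tube of level $j$ which they define. A point with coordinates in $\OO_\KK$ lies in $T_S$ if and only if it reduces to a point of $\overline U_S(\OO_\KK/(j))$. So $T_S$ does not depend on the lifts.

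The coordinate projections make the $T_S$ into a finite diagram $T_\bullet$. We set
\[ R\Gamma(T_{\bullet,C},\Lambda)=R\varprojlim_S R\Gamma(T_{S,C},\Lambda). \]
Through the \v{C}ech spectral sequence, the statements on base change, direct limits and invariants of $p$-groups which we use for each $T_S$ also hold for the diagram.

\begin{prop}\label{globaltube}
Let $\overline X=\fX/\pi^N$, with $\fX$ $h$-smooth and $j>2h$. Lift the coordinates of the frame to $\fX$. Then restriction gives a $G_K$-equivariant isomorphism $H^*(T_{\bullet,C},\Lambda)\simeq H^*(X_C,\Lambda)$.
\end{prop}

\begin{proof}
The lifted coordinates embed the open subset $\fU_S$ of $\fX$ as a closed subscheme of a formal affine space, with tube $T_S$. Apply Proposition \ref{tube} to each $\fU_S$, and descent to the covering $(U_\alpha)$ of $X$.
\end{proof}

\subsection{Tilted tubes}
Let $\Phi$ be a perfect valued field of characteristic $p$, with an untilt $\Phi^\sharp$ containing $K$. We pull $T_S$ back to the perfectoid polydisc $\Spa\Phi^\sharp\langle x^{1/p^\infty}\rangle$, and tilt. This gives a rational subset $T^\flat_{S,\Phi}$ of the perfectoid polydisc over $\Phi$. For an algebraically closed extension $\Psi$ of $\Phi$, set
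\[ R(\Psi)=\OO_{\Psi^\sharp}/(j)=W(\OO_\Psi)/(\xi,[\tau]),\qquad\text{where } v(\tau)=j. \]
This is an $A$-algebra, and a point $z=(z_1,z_2,\dots)$ with coordinates in $\OO_\Psi$ satisfies
\begin{equation}\label{points}
z\in T^\flat_{S,\Phi}\iff([z_1],[z_2],\dots)\in\overline U_S(R(\Psi)).
\end{equation}
A quasi-compact open subset of a perfectoid polydisc over $\Phi$ comes from a polydisc of finite type, so it is determined by its points of rank one. Hence \eqref{points} characterizes $T^\flat_{S,\Phi}$.

For $\Phi=\Omega$ and $\Phi^\sharp=C$, we have
\begin{equation}\label{ring}
R(\Psi)=A\otimes_{W[[u]]}W(\OO_\Psi)/[\tau],\qquad u\mapsto[t].
\end{equation}
This expression is the same for $K$ and for $K'$. So $T_\bullet$ and $T'_\bullet$ have the same tilt $T^\flat_{\bullet,\Omega}$. We fix $i$ and set
\[ V=H^i(T_{\bullet,C},\Lambda),\qquad V'=H^i(T'_{\bullet,C'},\Lambda),\qquad V^\flat=H^i(T^\flat_{\bullet,\Omega},\Lambda). \]
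Pull-back and tilting give a $G_K$-equivariant map $V\to V^\flat$ and a $G_{K'}$-equivariant map $V'\to V^\flat$.

\begin{lemma}\label{onto}
Let $D$ be a closed disc with radius in $|C^\times|$, contained in the unit disc over $C$. Let $D^\flat$ be the tilt of its preimage in the perfectoid disc, and let $b\in D(C)$. A locally constant function on $D^\flat$ takes each of its values at some $y\in\Omega$ with $y^\sharp=b$.
\end{lemma}

\begin{proof}
The space $|D^\flat|$ is the inverse limit of the preimages $D_\nu$ of $D$ under $x\mapsto x^{p^\nu}$. So a level set of the function is the preimage of an open and closed subset of some $D_\nu$. The map $D_\nu\to D$ is finite and flat, and $D$ is connected. Hence a non-empty level set maps onto $D$. The points above $b$ are the compatible systems of $p$-power roots of $b$, that is, the $y$ with $y^\sharp=b$.
\end{proof}

\begin{prop}\label{image}
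The maps $V\to V^\flat$ and $V'\to V^\flat$ are injective and have the same image.
\end{prop}

\begin{proof}
Let $n=\sum_\alpha n_\alpha$, and consider the multiplicative groups
\[ \Gamma=\{\delta\in\OO_\Omega\ \big|\ \delta^\sharp=1\}\quad\subset\quad\Delta=\{\delta\in\OO_\Omega\ \big|\ [\delta]=1\text{ in }R(\Omega)\}. \]
By \eqref{points}, $\Delta^n$ acts on $T^\flat_{\bullet,\Omega}$ by multiplying the coordinates. The group $\Gamma$ depends on $K$, but by \eqref{ring} the group $\Delta$ does not. It is thus enough to identify $V$ with the invariants of $\Delta^n$.

Let $T_\bullet^{(\nu)}$ be the preimage of $T_{\bullet,C}$ under the map which raises all coordinates to the power $p^\nu$. This map is finite, and the $p$-group $\mu_{p^\nu}(C)^n$ acts transitively on its geometric fibres. As $p$ is invertible in $\Lambda$, the module $V$ is the module of invariants of this group in $H^i(T^{(\nu)}_\bullet,\Lambda)$. By \cite[7.18]{Sch12}, $V^\flat$ is the direct limit of the $H^i(T^{(\nu)}_\bullet,\Lambda)$. Since $\Gamma=\varprojl_{}$\unskip$\mu_{p^\nu}(C)$, we get $V=(V^\flat)^{\Gamma^n}$.

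Let $D$ be the disc $v(x-1)\geq j$, so that $\Delta=D^\flat(\Omega)$. Choose one of the $n$ coordinates. Multiplying it by the coordinate of $D^\flat$ defines an automorphism of $T^\flat_{\bullet,\Omega}\times D^\flat$ over $D^\flat$. By base change, this induces an automorphism of the constant sheaf $V^\flat$ on $D^\flat$. So for $c\in V^\flat$, the map $\delta\mapsto\delta c$ on $\Delta$ is the restriction of a locally constant function on $D^\flat$. Lemma \ref{onto} with $b=1$ gives $\Delta c=\Gamma c$. Hence $\Gamma^n$ and $\Delta^n$ have the same invariants.
\end{proof}

From now on we identify $V$ and $V'$ with their common image. This identification respects cup products.

\section{The Galois action}\label{galois}

\subsection{Deligne's isomorphism}\label{deligne}
We recall the construction of \cite{Del84} in the language of tubes, as in \cite{HT} and \cite{Hat}. We need it only on the quotient by $G_K^{j-1}$.

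Set $R=R(\Omega)=\OO_C/(j)=\OO_{C'}/(j)$. For a finite $A$-algebra $B$, let $\pi_0(B)$ be the set of $A$-homomorphisms $B\to R$ up to homotopy. Here homotopy is the equivalence relation generated by identifying the values at $0$ and $1$ of a homomorphism $B\to R[\lambda]$. Both $G_K$ and $G_{K'}$ act on $\pi_0(B)$, through $R$.

Suppose that $B=A[x]/(f)$, with $f\in\OO_K[x]$ monic. The tube $Z=\{v(f)\geq j\}$ over $C$ is a disjoint union of discs, each of which contains a root of $f$. Two points of the same disc are joined by a linear homotopy, and every homotopy lifts to a map from the unit disc to $Z$. So $\pi_0(B)$ is the set of these discs.

Let $L/K$ be a finite Galois extension, and write $\OO_L=\OO_K[x]/(f)$. The formula $v(f(b))=\sum_g v(b-gx)$ and the expression for the Herbrand function in \cite[IV, \S3, Lemme 3]{Ser} show that
\begin{equation}\label{herbrand}
gx\text{ and }x\text{ lie in the same disc of }Z\iff g\in\Gal(L/K)^{j-1};
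\end{equation}
see also \cite[3.7]{AS}.

Assume that $G_K^{j-1}$ acts trivially on $L$. Let $f'\in\OO_{K'}[x]$ be monic and congruent to $f$. Since $N\geq2$, the ring $\OO_{K'}[x]/(f')$ is local with principal maximal ideal. It is therefore the ring of integers of a field $L'$. By \eqref{herbrand}, $\pi_0(B)$ has $\deg f$ elements, so $f'$ has one simple root in each class.

The group $\Gal(L/K)$ acts simply transitively on $\pi_0(B)$ through $B$. The actions of $G_K$ and $G_{K'}$ are transitive and commute with this one, so both have as image its whole centralizer. Hence $L'/K'$ is Galois, and its group is identified with $\Gal(L/K)$. Moreover $G_{K'}^{j-1}$ acts trivially on $L'$, by \eqref{herbrand}. The construction is symmetric in $K$ and $K'$, and $\pi_0$ is functorial. In the limit we obtain Deligne's isomorphism
\[ \Del:G_K/G_K^{j-1}\xrightarrow{\ \sim\ }G_{K'}/G_{K'}^{j-1}. \]
It is characterized by the property that $g$ and $\Del(g)$ act in the same way on all these sets $\pi_0(B)$.

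\subsection{A family of embeddings}\label{family}
In this subsection $k$ is algebraically closed. Let $L\subset C$ be any finite Galois extension of $K$, of degree $d$. Let $\varpi$ be a uniformizer of $L$ and $f$ its minimal polynomial, which is Eisenstein. We set $B=A[x]/(f)$, and write $Z^\flat$ for the tilted tube of $\Spec B$ over $\Omega$. A point $y\in Z^\flat(\Omega)$ has a class in $\pi_0(B)$, namely that of $x\mapsto[y]$. Let $o\in\pi_0(B)$ be the class of $x\mapsto\varpi$.

Write $\OO_L=W[[x]]/(E_L)$. Let $F_L$ be the completed perfection of $k((s))$, with $v(s)=1/d$. We give it the untilt defined by $E_L([s])$, which is the completion of $L(\varpi^{1/p^\infty})$. We get tilted tubes $T^\flat_{\bullet,F_L}$. Let $\mathcal H$ be the $i$-th direct image of $\Lambda$ by $T^\flat_{\bullet,F_L}\to\Spa F_L$. The analogue of \eqref{ring} shows that these objects depend only on the $A$-algebra $B$ with its generator $x$, and not on the lift $L/K$.

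Since $f$ is Eisenstein and $j>1$, the coordinate $y$ has constant valuation $1/d$ on $Z^\flat$. So $s\mapsto y$ defines a morphism $Z^\flat\to\Spa F_L$.

\begin{lemma}\label{product}
We have $T^\flat_{\bullet,F_L}\times_{F_L}Z^\flat=T^\flat_{\bullet,\Omega}\times_\Omega Z^\flat$, as open subsets of perfectoid polydiscs over $Z^\flat$.
\end{lemma}

\begin{proof}
Both sides are quasi-compact open subsets of perfectoid polydiscs over $\Omega$, so we may compare their points of rank one. Let $\Psi\supset\Omega$ be algebraically closed and $y\in Z^\flat(\Psi)$. The field $\Psi$ has two untilts over $K$, defined by $E([t])$ and by $E_L([y])$. By \eqref{points}, it is enough to show that they give the same quotient of $W(\OO_\Psi)$, with the same $A$-algebra structure.

Let $R(\Psi)$ be the quotient given by the first untilt. As $f([y])=0$ in $R(\Psi)$, there is a homomorphism of $\OO_K$-algebras $\OO_L\to R(\Psi)$ which sends $\varpi$ to $[y]$. Hence
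\[ E_L([y])=\alpha E([t])+\beta[\tau] \]
for some $\alpha,\beta\in W(\OO_\Psi)$. In the Witt ring of the residue field of $\Psi$, this becomes $E_L(0)=\bar\alpha E(0)$. Both $E_L(0)$ and $E(0)$ are $p$ times a unit, so $\alpha$ is a unit of the local ring $W(\OO_\Psi)$. The two quotients are therefore equal.

Finally, write $\pi=P(\varpi)$ with $P\in W[[x]]$. The second algebra structure sends $\pi$ to $P([y])$. This equals $\pi$ in $R(\Psi)$, since $\OO_L\to R(\Psi)$ is $\OO_K$-linear.
\end{proof}

By base change, Lemma \ref{product} identifies the pull-back of $\mathcal H$ to $Z^\flat$ with the constant sheaf $V^\flat$. So a global section $\sigma$ of $\mathcal H$ gives a locally constant function
\[ \varphi_\sigma:|Z^\flat|\to V^\flat. \]
A section of $\mathcal H$ is determined by its germ at one geometric point. Hence $\sigma$ is determined by the value of $\varphi_\sigma$ at one point of $Z^\flat(\Omega)$.

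\begin{lemma}\label{orbit}
Let $c\in V$ be fixed by $G_L$. There is a section $\sigma$ of $\mathcal H$ with the following property: if $g\in G_K$ and $y\in Z^\flat(\Omega)$ has class $go$, then $\varphi_\sigma(y)=gc$.
\end{lemma}

\begin{proof}
Choose $y_0\in\Omega$ with $y_0^\sharp=\varpi$. The embedding $F_L\to\Omega$ given by $s\mapsto y_0$ is the tilt of an $L$-embedding $F_L^\sharp\to C$. It identifies $G_{F_L}$ with a subgroup of $G_L$, and the stalk of $\mathcal H$ with $V^\flat$. So $c$ is the germ of a global section $\sigma$. By functoriality, $\varphi_\sigma(g_1y_0)=g_1c$ for all $g_1\in G_K$.

The polynomials $x^{p^\nu}-\varpi$ are irreducible over $L$. It follows that every $y$ with $y^\sharp=g\varpi$ is of the form $g_1y_0$ with $g_1\in gG_L$. So $\varphi_\sigma$ equals $gc$ at all these points. By Lemma \ref{onto}, it equals $gc$ on the whole preimage of the disc of $Z$ which contains $g\varpi$.
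\end{proof}

\subsection{Ramification and equivariance}
We return to an arbitrary perfect residue field.

\begin{prop}\label{equiv}
The groups $G_K^{j-1}$ and $G_{K'}^{j-1}$ act trivially on $V=V'$, and the two resulting actions correspond under $\Del$.
\end{prop}

\begin{proof}
Assume first that $k$ is algebraically closed. Let $c\in V$, and choose a finite Galois extension $L$ such that $G_L$ fixes $c$. By Lemma \ref{orbit}, $gc$ depends only on $go$. By \eqref{herbrand}, $G_K^{j-1}$ fixes $o$, hence it fixes $c$. The same holds for $K'$.

We can therefore choose corresponding extensions $L$ and $L'$ as in \S\ref{deligne}, such that $c$ is fixed by $G_L$ and by $G_{L'}$. We take $f$ Eisenstein, and let $\varpi'$ be the root of $f'$ of class $o$. Then $Z^\flat$, $\mathcal H$ and the identification of Lemma \ref{product} are the same for $L/K$ and for $L'/K'$. Lemma \ref{orbit} gives two sections $\sigma$ and $\sigma'$ of $\mathcal H$, one for each field. Both $\varphi_\sigma$ and $\varphi_{\sigma'}$ take the value $c$ at the points of class $o$, so $\sigma=\sigma'$. If $g'=\Del(g)$, then $go=g'o$. Evaluating at a point of this class gives $gc=g'c$.

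In general, replace $K$ and $K'$ by the completions of their maximal unramified extensions. This does not change $\Omega$, $R$ or $V$. It replaces each algebra $B$ of \S\ref{deligne} by a product of algebras of the same kind, and leaves $\pi_0(B)$ unchanged. So it replaces $\Del$ by its restriction to inertia. The first assertion follows, and so does the second for inertia groups.

It remains to note that $G_K$ is generated by inertia and by $G_F$, because $F^\sharp$ has residue field $k$. An element of $G_F$ is the same automorphism of $\Omega$ whether it is seen in $G_K$ or in $G_{K'}$. Its two images therefore correspond under $\Del$, and act in the same way on $V^\flat$.
\end{proof}

\subsection{Statement of the main theorem}\label{statement}
As usual, cohomology with coefficients in $\Z_\ell$ is the inverse limit of the groups with coefficients in $\Z/\ell^\nu\Z$, and we invert $\ell$ to get coefficients in $\Q_\ell$.

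\begin{theo}\label{main}
Let $\Lambda$ be $\Z/m\Z$ with $m$ prime to $p$, or $\Z_\ell$ or $\Q_\ell$ with $\ell\neq p$. Let $\fX$ be $h$-smooth over $\OO_K$.
\begin{enumerate}
\item The group $G_K^u$ acts trivially on $H^*(X_C,\Lambda)$ for $u>\max(0,2h-1)$.
\item Let $K'$ be $N$-close to $K$, with $N\geq2$ and $N>2h$, and let $\fX'$ be $h$-smooth over $\OO_{K'}$. Every $A$-isomorphism $\fX/\pi^N\simeq\fX'/\pi'^N$ induces an isomorphism of graded algebras $H^*(X_C,\Lambda)\simeq H^*(X'_{C'},\Lambda)$ which is equivariant for $\Del$.
\item These isomorphisms commute with pairs of morphisms over $\OO_K$ and $\OO_{K'}$ which agree modulo $\pi^N$.
\end{enumerate}
\end{theo}

\begin{proof}
All our maps are natural in the coefficients, so we may take $\Lambda=\Z/m\Z$.

For (1), choose a rational $j$ with $\max(1,2h)<j\leq u+1$ and an integer $N\geq j$. Then apply Propositions \ref{globaltube} and \ref{equiv} with $K'=K$.

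For (2), take $j=N$. Choose a frame of the common reduction, and lift its coordinates to $\fX$ and to $\fX'$. Propositions \ref{globaltube}, \ref{image} and \ref{equiv} give
\[ H^*(X_C,\Lambda)\simeq H^*(T_{\bullet,C},\Lambda)=H^*(T'_{\bullet,C'},\Lambda)\simeq H^*(X'_{C'},\Lambda). \]
These maps commute with restriction to a subfamily of charts which still covers. Two lifted frames are both contained in their disjoint union, so the composite does not depend on the choices.

For (3), let $\psi:\fX\to\fY$ and $\psi':\fX'\to\fY'$ agree modulo $\pi^N$. Repeating charts if necessary, we can index the frames by the same set, in such a way that the chart $\alpha$ of the source maps into the chart $\alpha$ of the target. We add the pull-backs of the coordinates of the target to those of the source. Then $\psi$ and $\psi'$ are induced by the same coordinate projections. These act on the tubes and on their tilts, compatibly with all the maps above.
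\end{proof}

\section{Open varieties and some consequences}\label{complements}

\begin{prop}
In Theorem \ref{main}, assume that $\fX$ and $\fX'$ are proper schemes. Let $\mathfrak D_1,\dots,\mathfrak D_r\subset\fX$ and $\mathfrak D'_1,\dots,\mathfrak D'_r\subset\fX'$ be closed subschemes which agree modulo $\pi^N$. Assume that they, and all their scheme-theoretic intersections, are $h$-smooth. Let $D$ and $D'$ be the unions of their generic fibres. Then there are isomorphisms
\[ H^i_c((X\setminus D)_C,\Lambda)\simeq H^i_c((X'\setminus D')_{C'},\Lambda) \]
which are equivariant for $\Del$.
\end{prop}

\begin{proof}
Take $j=N$, and let $T_S^\partial\subset T_S$ be the union of the tubes of the $\mathfrak D_\nu\cap\fU_S$. An intersection of tubes is the tube of the intersection. So by Proposition \ref{tube} and Mayer--Vietoris, $T_S^\partial$ has the same cohomology as $D\cap U_S$. The left-hand side is therefore the relative cohomology of the pair $(T_\bullet,T_\bullet^\partial)$.

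Like $T_S$, the set $T_S^\partial$ is a quasi-compact open set defined by a condition modulo $(j)$. Its tilt is thus the same for $K$ and $K'$, is stable under $D^\flat$ in the proof of Proposition \ref{image}, and satisfies Lemma \ref{product}. Base change, direct limits and invariants of $p$-groups pass to relative cohomology by the five lemma. So the proofs of Propositions \ref{image} and \ref{equiv} apply to the pair.
\end{proof}

\begin{cor}
Let $Q$ be a form over $\OO_K$ whose discriminant has finite valuation $\delta$. Let $K'$ be $N$-close to $K$, with $N\geq2$ and $N>2\delta$. Let $Q'$ be a form over $\OO_{K'}$ congruent to $Q$ modulo $\pi^N$. Then the cohomology groups of the projective hypersurfaces $Q=0$ and $Q'=0$ correspond under $\Del$.
\end{cor}

\begin{proof}
The discriminant of $Q'$ also has valuation $\delta$, so it is enough to show that $Q=0$ is $\delta$-smooth. Let $a$ be an integral point of a standard affine chart with $v(Q(a))>2\delta$. Suppose that all the partial derivatives of $Q$ in this chart have valuation larger than $\delta$ at $a$. Removing the constant and linear terms of the expansion at $a$ then gives a singular form, congruent to $Q$ modulo $(j)$ for some $j>\delta$. This contradicts the definition of $\delta$. So some derivative has valuation at most $\delta$, and Hensel's lemma in one variable applies.
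\end{proof}

The theorem also transfers results from characteristic $p$ to characteristic $0$.

\begin{cor}
Let $K$ be a finite extension of $\Q_p$ with ramification index $e\geq2$. Let $\mathcal Y\to S$ be a proper flat morphism, with $S$ smooth over $W$. Let $\fX$ be its fibre over a point of $S(\OO_K)$, and assume that $\fX$ satisfies $(J_h)$ with $2h<e$. Then each $H^i(X_C,\Q_\ell)$ satisfies the weight-monodromy conjecture, and the traces of the Weil group on it are independent of $\ell\neq p$.
\end{cor}

\begin{proof}
The field $K'=k((t))$ is $e$-close to $K$. Since $S$ is smooth, the reduction modulo $p$ of our point lifts to $S(k[[t]])$. Let $\fX'$ be the fibre over such a lift. By Lemmas \ref{newton} and \ref{inherit}, $\fX$ and $\fX'$ are $h$-smooth. Both assertions are known for the smooth proper $K'$-variety $X'$: see \cite{Del80} and \cite{ItoT} for the first, and \cite{LZ} for the second. We conclude by Theorem \ref{main}, since $\Del$ preserves inertia and induces the identity on $\Gal(\bar k/k)$.
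\end{proof}

\begin{rem}\label{sharp}
Let $h\geq1$ be an integer. If a monic quadratic polynomial $f$ over $\OO_K$ has roots $b_1,b_2$ with $v(b_1-b_2)=h$, then $f=0$ is $h$-smooth, because $v(f(a))=v(a-b_1)+v(a-b_2)$. This gives two examples.

\textbf{The inequality $N>2h$ is optimal for every $p$.} Let $k$ be finite, and choose $\gamma\in\OO_K$ such that $y^2-y-\gamma$ is irreducible over $k$. The equations
\[ x^2-\pi^hx=0\qquad\text{and}\qquad x^2-\pi^hx-\gamma\pi^{2h}=0 \]
are $h$-smooth and agree modulo $\pi^{2h}$. The group $G_K$ acts trivially on $H^0$ for the first, but not for the second. Products with a projective space give examples in every dimension.

\textbf{The ramification bound is optimal for $p=2$.} Over $k((\pi))$, the equation $x^2+\pi^hx+\pi=0$ is $h$-smooth. It defines a quadratic extension whose ramification break is $2h-1$.
\end{rem}

\end{document}
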